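\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\pf}{\noindent{\bf Proof. \ }}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\thh}{\operatorname{THH}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Tor}{\operatorname{Tor}}
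\newcommand{\gr}{\operatorname{gr}}
\newcommand{\map}{\operatorname{map}}

\title{On The Growth of the Algebraic $K$-Theory of Finite Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the algebraic $K$-groups of a finite commutative ring grow. If $A$ is local and not a field, then $\log|K_n(A)|$ has the same exponential growth rate as the Betti numbers of the residue field. In particular, $\log|K_n(A)|$ is bounded by a polynomial if and only if $A$ is a complete intersection. The proof combines a lower bound for topological Hochschild homology with an asymptotic form of Goodwillie's theorem at the residue characteristic. The method behind the lower bound also proves Vigu\'e-Poirrier's conjecture that the free loop space of a rationally hyperbolic finite complex has exponentially growing Betti numbers.
\end{abstract}

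\maketitle
\tableofcontents

\section{Introduction}

Finite local rings are the smallest singular objects in algebraic geometry, and trace methods have made a number of their $K$-groups computable. After Quillen's calculation for finite fields \cite{Qui} came truncated polynomial algebras in one variable \cite{HM}, many truncated polynomial algebras in several variables \cite{AGHL}, and the rings $\ZZ/p^r$ \cite{Ang,AKN}. The double points $k[x_1,\ldots,x_d]/(x_1,\ldots,x_d)^2$ were treated by Lindenstrauss and McCarthy \cite{LM}, and over perfectoid rings by Riggenbach \cite{Rig}.

These answers are of two very different sizes. For $k[x]/x^r$ the number $\log|K_n|$ grows linearly in $n$. For a double point with $d\geq 2$ the groups are indexed by cyclic words in $d$ letters, and $\log|K_n|$ is roughly $d^n/n$. Each calculation depends on an explicit model which a general singularity does not have, so they do not tell us which behavior to expect of an arbitrary ring. The purpose of this paper is to answer this question for all finite commutative rings.

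Such a ring is a product of local rings, so let $A$ be local with maximal ideal $\m$ and residue field $k$. Set
\[
e=\dim_k\m/\m^2,\qquad \beta_n=\dim_k\Tor^A_n(k,k),\qquad \kappa(A)=\limsup_{n\to\infty}\beta_n^{1/n}.
\]
The number $\kappa(A)$ is known as the curvature of $k$. When $A$ is Artinian and not a field, it equals $1$ if $A$ is a complete intersection, and it is finite and greater than $1$ otherwise \cite[Corollary 8.2.2]{Avr}. We prove the following.

\begin{thm}\label{thm: main}
Let $A$ be a finite commutative local ring of residue characteristic $p$ which is not a field. Then
\[
\limsup_{n\to\infty}\big(\log|K_n(A)|\big)^{1/n}=\kappa(A).
\]
More precisely:
\begin{enumerate}
\item if $A$ is a complete intersection, then $\log|K_n(A)|=O(n^{2e+1})$;
\item if $A$ is not a complete intersection, then already
\[
\limsup_{n\to\infty}\big(\dim_{\FF_p}K_n(A)/p\big)^{1/n}=\kappa(A)>1.
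\]
\end{enumerate}
\end{thm}

\begin{rem}
The ring $A$ need not be graded or contain a field, and $p=2$ is allowed. The theorem concerns a limit superior, and we make no claim about the size of $K_n(A)$ in a prescribed degree.
\end{rem}

Thus the orders of the $K$-groups detect whether a finite commutative ring is a complete intersection, and there is no growth between the polynomial and the exponential.

Rationally, Goodwillie's theorem \cite{Goo} identifies the relative $K$-theory of a nilpotent ideal with cyclic homology. At the residue characteristic this fails because of the cyclotomic Frobenius, although Brun \cite{Bru} showed that it survives in a range of low degrees. One half of our proof shows that in high degrees the failure is exponentially small compared to the groups themselves. Write $H_*(-)$ for the mod $p$ homology of a spectrum and $\TT$ for the circle group.

\begin{thm}\label{thm: comparison}
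For $A$ as in Theorem~\ref{thm: main},
\[
\Big|\dim H_n\big(K(A,\m)\big)-\dim H_{n-1}\big(\thh(A,\m)_{h\TT}\big)\Big|\leq \kappa(A)^{n/p}\exp(o(n)).
\]
\end{thm}

The other half is a lower bound for $\thh(A)$. Hochschild homology of a singular commutative algebra is known to be nonzero in infinitely many degrees \cite{AV}, but we need its exact growth rate. This is the algebraic counterpart of an old problem about the free loop space $LX$ of a space $X$, and our argument applies there as well. A simply connected finite complex $X$ is called rationally hyperbolic if $\pi_*(X)\otimes\QQ$ is infinite dimensional. In this case $\kappa(X)=\limsup_n(\dim\pi_n(X)\otimes\QQ)^{1/n}$ is finite and greater than $1$ \cite{FHT09}.

\begin{thm}\label{thm: loops}
Let $X$ be a rationally hyperbolic, simply connected finite complex, and let $b_n(LX)=\dim H^n(LX;\QQ)$. Then
\[
\limsup_{n\to\infty}b_n(LX)^{1/n}=\kappa(X)\qquad\text{and}\qquad \liminf_{n\to\infty}\Big(\sum_{i\leq n}b_i(LX)\Big)^{1/n}\geq\sqrt{\kappa(X)}.
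\]
\end{thm}

Exponential growth was conjectured by Vigu\'e-Poirrier \cite{Vig}, following Gromov's work on closed geodesics \cite{Gro}. To our knowledge it was previously known only for special classes of spaces. We discuss these in Section~\ref{sec: loops}.

\subsection{Outline}
Section~\ref{sec: reduction} passes from $K$-theory to $\TC$. In Section~\ref{sec: THH} we find the growth rate of $\thh(A)$ by removing the variables of degree less than $N$ from a minimal model of $A$ and letting $N$ vary. Section~\ref{sec: filtered} builds a filtration of $\thh(A)$ in which weight is bounded by degree, up to a nilpotent error. The Frobenius multiplies weights by $p$, so in degree $n$ it only matters in weights up to about $n/p$. Section~\ref{sec: TC} makes this precise and proves Theorems~\ref{thm: main} and~\ref{thm: comparison}. Section~\ref{sec: examples} gives examples, the analogue in characteristic zero, and the proof of Theorem~\ref{thm: loops}.

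\section{Reduction to an estimate for \texorpdfstring{$\TC$}{TC}}\label{sec: reduction}

We write $\ell(G)$ for the length of a finite abelian group $G$, or for the dimension of a rational vector space $G$. For a connective spectrum $M$ with homotopy groups of finite length, put
\[
P_M(t)=\sum_{n\geq0}\ell(\pi_nM)\,t^n.
\]
The symbol $\preceq$ means coefficientwise inequality of power series. The \emph{growth rate} of a sequence $a_n\geq0$ is $\max(1,\limsup a_n^{1/n})$. It is unchanged by shifting the index, by taking partial sums, and by multiplying by positive factors of the form $\exp(o(n))$. Tensor products of spectra and modules over them are derived.

Let $A$ be as in Theorem~\ref{thm: main}, and abbreviate $\kappa=\kappa(A)$. Since $\m$ is nilpotent, the Dundas--Goodwillie--McCarthy theorem \cite[Theorem 7.0.0.2]{DGM} gives
\[
K(A,\m)\simeq\TC(A,\m).
\]
The groups $K_n(A)$ are finite for $n\geq1$ \cite[Proposition IV.1.16]{Wei}, and the relative groups are $p$-power torsion \cite[Theorem D]{LT}. By \cite{Qui}, the group $K_{2i-1}(k)$ has order $|k|^i-1$ and $K_{2i}(k)=0$ for $i\geq 1$. Hence $\TC(A,\m)$ is connective with finite homotopy groups, and for $n\geq1$
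\[
K_n(A)\cong K_n(k)\oplus\TC_n(A,\m),
\]
where the second summand is the $p$-primary part. As $\log|K_n(k)|=O(n)$ is unbounded, Theorem~\ref{thm: main} follows from the next statement.

\begin{thm}\label{thm: TC}
Let $A$ be as in Theorem~\ref{thm: main}.
\begin{enumerate}
\item The growth rate of $\ell(\TC_n(A,\m))$ is at most $\kappa$. If $A$ is a complete intersection, then $\ell(\TC_n(A,\m))=O(n^{2e+1})$.
\item The growth rate of $\dim_{\FF_p}\TC_n(A,\m)/p$ is at least $\kappa$.
\end{enumerate}
\end{thm}

\section{The growth of \texorpdfstring{$\thh$}{THH}}\label{sec: THH}

In this section $A$ is an Artinian local ring, not a field, whose residue field $k$ is either finite or a number field. In the first case $\thh_*(k)=k[\mu]$ with $|\mu|=2$, by B\"okstedt periodicity. In the second case $\thh(k)\simeq k$.

\subsection{Recollection of minimal models}
By Cohen's structure theorem we may write $A=Q/I$, where $(Q,\n)$ is a complete regular local ring and $I\subseteq\n^2$. Choose generators $x_1,\ldots,x_e$ of $\n$. For a graded set $Y$, let $Q[Y]$ be the algebra which is exterior on the variables of odd degree and polynomial on those of even degree.

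\begin{thm}[{\cite[Sections 7.1--7.3]{Avr}}]\label{thm: model}
There are finite sets $Y_i$ of variables of degree $i\geq1$, a differential $\partial$ on $Q[Y]$ with $Y=\coprod_{i\geq1}Y_i$, and a quasi-isomorphism of commutative differential graded $Q$-algebras $Q[Y]\to A$, such that $\partial Y\subseteq(\n,Y)^2$. Moreover
\begin{equation}\label{eqn: product}
\sum_{n\geq0}\beta_nt^n=(1+t)^e\prod_{i\text{ even}}(1+t^{i+1})^{|Y_i|}\prod_{i\text{ odd}}(1-t^{i+1})^{-|Y_i|}.
\end{equation}
If $A$ is a complete intersection, then $|Y_1|=e$ and $Y_i$ is empty for $i\geq2$.
\end{thm}

For $0<t<1$, the product in (\ref{eqn: product}) converges exactly when $\sum_i|Y_i|t^i$ does. Therefore the growth rate of $|Y_i|$ is $\kappa$.

Let $g_n$ be the dimension of the part of degree at most $n$ of the graded vector space $k[Y]\otimes_k\Tor^A_*(k,k)$. The same convergence criterion shows that
\begin{equation}\label{eqn: g}
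\text{$g_n$ has growth rate $\kappa$, and $g_n=O(n^e)$ if $A$ is a complete intersection.}
\end{equation}

We will use three times the following formula, valid for a map of $\EE_\infty$-rings $R\to S$ and equally in filtered or graded spectra:
\begin{equation}\label{eqn: coefficients}
\thh(R)\otimes_RS\simeq S\otimes_{R\otimes R}R\simeq S\otimes_{S\otimes S}(S\otimes_RS).
\end{equation}

\begin{lem}\label{lem: THH upper}
We have $P_{\thh(A)}\preceq\ell(A)(1-t^2)^{-1}\sum_n\beta_nt^n$.
\end{lem}
\pf A composition series of $A$ filters $\thh(A)$ by copies of $\thh(A)\otimes_Ak$. Apply (\ref{eqn: coefficients}) and filter $k\otimes_Ak$ by its Postnikov tower. Each $\Tor^A_n(k,k)$ is a symmetric $k$-bimodule, so the $n$th layer contributes $\beta_n$ copies of $\Sigma^n\thh(k)$.\qed

\subsection{Removing variables}
For $N\geq1$ let
\[
B_N=k[Y_{\geq N}]
\]
be the quotient of $Q[Y]$ by the differential ideal generated by $\n$ and the variables of degree less than $N$. Its differential is decomposable. We bound the Hochschild homology $\HH(B_N)=\HH(B_N/k)$ from above in terms of $\thh(A)$, and from below in terms of the variables.

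\begin{lem}\label{lem: Kunneth}
Let $R\to S$ be a map of connective $\EE_\infty$-rings, and let $M$ be a connective $R$-module with homotopy groups of finite length. Suppose that $\pi_*S$ has a graded free resolution over $\pi_*R$ with $f_n$ generators in total degree $n$, and put $f=\sum f_nt^n$. Then $P_{M\otimes_RS}\preceq f\cdot P_M$.
\end{lem}
\pf The $E^2$ page of the K\"unneth spectral sequence \cite[Theorem IV.4.1]{EKMM} is the homology of the tensor product of $\pi_*M$ with this resolution.\qed

\begin{prop}\label{prop: removing}
For every $N\geq1$,
\[
P_{\HH(B_N)}\preceq P_{\thh(A)}\cdot\frac{1+t^3}{(1-t)^e}\cdot\prod_{1\leq i<N}\ \prod_{a>i}(1-t^a)^{-3|Y_i|}.
\]
\end{prop}
\pf Write $\ZZ[x]=\ZZ[x_1,\ldots,x_e]$. Since the $x_i$ form a regular sequence generating $\n$, we have $B_1\simeq A\otimes_Qk\simeq A\otimes_{\ZZ[x]}\ZZ$ as $\EE_\infty$-rings. The functor $\thh$ preserves pushouts of $\EE_\infty$-rings, and $\thh(\ZZ[x])\simeq\thh(\ZZ)\otimes_\ZZ\HH(\ZZ[x]/\ZZ)$ compatibly with the augmentations. Therefore
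\[
\thh(B_1)\simeq\thh(A)\otimes_{\HH(\ZZ[x]/\ZZ)}\ZZ,\qquad \HH(B_1)\simeq\thh(B_1)\otimes_{\thh(k)}k.
\]
For the first tensor product we resolve $\ZZ$ over $\Omega^*_{\ZZ[x]}$, with $f=(1+t)^e(1-t^2)^{-e}=(1-t)^{-e}$. For the second we may take $f\preceq1+t^3$. Lemma~\ref{lem: Kunneth} now gives the case $N=1$.

Next remove the variables one at a time, in order of increasing degree. Let $B$ be the algebra reached at some stage, and let $y$ be a remaining variable of lowest degree $i$. Then $y$ is a cycle and $B$ is semifree over $k[y]$, so
\[
\HH(B/(y))\simeq\HH(B)\otimes_{\HH(k[y])}k.
\]
If $i$ is even, then $\HH_*(k[y])$ is the tensor product of a polynomial algebra on $y$ and an exterior algebra on a class $dy$ of degree $i+1$. The minimal resolution of $k$ has $f=(1+t^{i+1})/(1-t^{i+2})$.

If $i$ is odd, then $\HH_*(k[y])$ is the tensor product of an exterior algebra on $y$ and a divided power algebra on $dy$. In characteristic zero this gives $f=(1+t^{i+2})/(1-t^{i+1})$. In characteristic $p$, the divided power algebra is a tensor product of truncated polynomial algebras of height $p$ on classes of degree $p^j(i+1)$, and so
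\[
f=\frac1{1-t^{i+1}}\prod_{j\geq0}\frac{1+t^{p^j(i+1)+1}}{1-t^{p^{j+1}(i+1)+2}}.
\]
In every case $f\preceq\prod_{a>i}(1-t^a)^{-3}$, and Lemma~\ref{lem: Kunneth} completes the induction.\qed

\begin{prop}\label{prop: classes}
For every $N\geq1$,
\[
\prod_{N\leq i\leq2N}(1+t^{i+1})^{|Y_i|}\preceq P_{\HH(B_N)}.
\]
\end{prop}
\pf Nonzero decomposable elements of $B_N$ have degree at least $2N$. Hence every variable $y$ with $N\leq|y|\leq2N$ is a cycle, and $dy=1\otimes y$ is a cycle of degree $|y|+1$ in the Hochschild complex. We claim that the shuffle products $dy_1\cdots dy_r$, taken over all sets of distinct such variables, are linearly independent in homology.

Let $V$ be the span of these variables. Killing all products and all other variables defines a map from $B_N$ to the square zero extension $k\oplus V$ with zero differential. It induces a map from the Hochschild complex of $B_N$ to the normalized bar complex computing $\Tor^{k\oplus V}(k,k)$. The latter has zero differential, and has as a basis the words in the variables. The image of $dy_1\cdots dy_r$ is $\sum_\sigma\pm[y_{\sigma(1)}|\cdots|y_{\sigma(r)}]$. These elements are nonzero, and different sets of variables involve disjoint sets of words. This proves the claim.\qed

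\subsection{The doubling inequality}
For a fixed $N$ the two propositions say nothing about exponential growth, since the explicit factors in both converge for all $t<1$. The information comes from comparing them as $N$ varies.

\begin{thm}\label{thm: THH}
The growth rate of $\ell(\thh_n(A))$ is $\kappa$.
\end{thm}
\pf It is at most $\kappa$ by Lemma~\ref{lem: THH upper}. For the converse, suppose that $0<t<1$ and $P_{\thh(A)}(t)<\infty$. We must show that $\kappa\leq1/t$. Put
\[
S(N)=\sum_{1\leq i<N}|Y_i|\,t^{i+1}.
\]
Evaluate Propositions~\ref{prop: removing} and~\ref{prop: classes} at $t$ and take logarithms. We have $\log(1+u)\geq u/2$ for $0\leq u\leq1$, and $-\sum_{a>i}\log(1-t^a)\leq t^{i+1}/(1-t)^2$. This gives
\[
\tfrac12\big(S(2N)-S(N)\big)\leq C_0+\frac{3}{(1-t)^2}\,S(N),
\]
where $C_0$ does not depend on $N$. Consequently there is a constant $C$ with
\begin{equation}\label{eqn: doubling}
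1+S(2N)\leq C\big(1+S(N)\big)\qquad\text{for all }N\geq1.
\end{equation}
Since $S$ is nondecreasing, it follows that $S(N)$ is bounded by a polynomial in $N$. The same is then true of $|Y_i|t^{i+1}$ as a function of $i$. So the growth rate of $|Y_i|$, which is $\kappa$, is at most $1/t$.\qed

\section{\texorpdfstring{$\thh$ as a filtered $\TT$-spectrum}{THH as a filtered T-spectrum}}\label{sec: filtered}

For this section and the next, $A$ is again finite, with residue characteristic $p$. Fix $\nu$ with $\m^\nu=0$, and put
\[
c=p\nu.
\]

A filtered spectrum $M$ is a tower $\cdots\to M^{w+1}\to M^w\to\cdots$ indexed by $w\in\ZZ$. We call $w$ the weight, write $\gr^wM=M^w/M^{w+1}$, and use Day convolution as the tensor product. The shift $M(j)$ is defined by $M(j)^w=M^{w-j}$. For $j\geq0$, the transition maps of the tower give a canonical map $M(-j)\to M$.

\begin{defn}
A filtered spectrum $M$ is steep if $M^w$ is $w$-connective for every $w$.
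\end{defn}

Steep filtered spectra are closed under colimits, extensions, tensor products, and the operations $M\mapsto\Sigma^qM(q)$.

We use the following form of filtered $\thh$, which goes back to Brun \cite{Bru}.

\begin{thm}[{\cite[Section 3 and Appendix A]{AMMN}}]\label{thm: filtered THH}
Let $R$ be a filtered ring spectrum which is constant in weights $\leq0$. Its cyclic bar construction $\thh(R)$ is a filtered spectrum with $\TT$-action, and $\gr\thh(R)\simeq\thh(\gr R)$. There are equivariant Frobenius maps
\[
\varphi_p:\thh(R)^w\to\big(\thh(R)^{pw}\big)^{tC_p},\qquad w\geq0,
\]
compatible with the transition maps. With these, $w\mapsto\thh(R)^w$ is a tower of cyclotomic spectra with $\thh(R)^0\simeq\thh(R^0)$ and $\gr^0\thh(R)\simeq\thh(\gr^0R)$.
\end{thm}

\subsection{The weight filtration}
Give the elements of $\n$ weight $1$, and give each $y\in Y$ weight $|y|+1$. Let $\bA^w\subseteq Q[Y]$ be the span of the elements $ay_1\cdots y_r$ with $a\in\n^j$ and $j+\sum(|y_i|+1)\geq w$. Each term of $\partial y$ has degree $|y|-1$ and at least two factors, hence has weight at least $|y|+1$. So $\bA$ is a filtered commutative differential graded algebra, and we regard it as a filtered $\EE_\infty$-ring. It satisfies $\bA^w\simeq A$ for $w\leq0$ and $\gr^0\bA=k$. Also
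\begin{equation}\label{eqn: weight vs degree}
\text{every element of $Q[Y]$ of degree $q$ lies in $\bA^q$.}
\end{equation}
Let $\bk$ be the $\bA$-algebra which is $k$ in weights $\leq0$ and zero in positive weights. It is steep.

\begin{lem}\label{lem: cells}
The $\bA$-module $\bk$ has an exhaustive increasing filtration, indexed by $q\geq0$, whose $q$th quotient is a sum of $\beta_q$ copies of $\Sigma^q\bA(q)$.
\end{lem}
\pf We carry out Tate's construction while keeping track of weights. List $x_1,\ldots,x_e$, followed by the elements of $Y$ in order of increasing degree. Let $R_j$ be the quotient of $\bA$ by the first $j$ entries of the list. We construct filtered algebras $F_j$ over $\bA$ and maps $F_j\to R_j$ which are surjective quasi-isomorphisms in each weight, starting from $F_0=\bA$.

The next entry $y$ of the list is a cycle of $R_j$ of weight $|y|+1$. Adjoin to $R_j$ a variable $y'$, of degree and weight both equal to $|y|+1$, with $\partial y'=y$. It is an exterior variable if $|y|$ is even, and a divided power variable if $|y|$ is odd. In the even case multiplication by $y$ is injective on $R_j$ and on $\gr R_j$. In the odd case its kernel equals its image on both. Thus $R_j\langle y'\rangle\to R_{j+1}$ is a surjective quasi-isomorphism in each weight. Now lift $y$ to a cycle $\tilde y\in F_j^{|y|+1}$, and put $F_{j+1}=F_j\langle y'\rangle$ with $\partial y'=\tilde y$. Filtering by powers of $y'$ shows that $F_{j+1}\to R_j\langle y'\rangle$ is also a surjective quasi-isomorphism in each weight.

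The union $F$ of the $F_j$ is equivalent to $\bk$. It is free over $\bA$ on the divided power monomials in the new variables. Each monomial has weight equal to its degree, and by (\ref{eqn: product}) there are $\beta_q$ monomials of degree $q$. Filter $F$ by the degree of these monomials.\qed

In particular, if $M$ is a steep $\bA$-module, then $M\otimes_\bA\bk$ is steep. So $\bk\otimes_\bA\bk$ is steep, and by (\ref{eqn: coefficients}) and the bar construction
\begin{equation}\label{eqn: steep}
\thh(\bA)\otimes_\bA\bk\ \text{ is steep.}
\end{equation}

\subsection{Nilpotence of the transition maps}
The filtered spectrum $\thh(\bA)$ is not itself steep, because $\n^w$ has weight $w$ and degree zero. The nilpotence of $\m$ provides a substitute. We need it in a $C_p$-equivariant form, since we will pass to homotopy orbits.

\begin{prop}\label{prop: nilpotence}
For every $w$, the transition map $\thh(\bA)^{w+c}\to\thh(\bA)^w$ factors $C_p$-equivariantly through a $(w+1)$-connective spectrum with $C_p$-action.
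\end{prop}
\pf Let $\bA'$ be the ring $A$ with its $\m$-adic filtration. The map $Q[Y]\to A$ makes it an $\bA$-algebra. As an $\bA$-module, it is a finite extension of modules $\bk(i)$ with $0\leq i<\nu$. We first show that the canonical map $\bA(-\nu)\to\bA$ factors as
\begin{equation}\label{eqn: factor}
\bA(-\nu)\to\bA'(-\nu)\xrightarrow{\ \sigma\ }\bA
\end{equation}
in $\bA$-modules.

Let $\underline A$ be the constant filtered module with value $A$, and let $J$ be the cofiber of $\bA\to\underline A$. Then $J^w=\bA^0/\bA^w$ vanishes for $w\leq0$, and by (\ref{eqn: weight vs degree}) it has no homotopy in degrees $\geq w$. For $j\leq0$, the mapping spectrum
\[
\map_\bA\big(\Sigma^q\bA(q+j),J\big)\simeq\Sigma^{-q}J^{q+j}
\]
therefore has no homotopy in nonnegative degrees. This property is preserved by extensions and limits. By Lemma~\ref{lem: cells} it holds for $\map_\bA(\bk(j),J)$ when $j\leq0$, and hence for $\map_\bA(\bA'(-\nu),J)$. Thus the evident map $\bA'(-\nu)\to\underline A$ lifts to a map $\sigma$ into $\bA$. The composite (\ref{eqn: factor}) is classified by the element $1\in\pi_0\bA^{-\nu}=A$, so it is the canonical map.

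Since $\bA$ is an $\EE_\infty$-ring, $\thh(\bA)$ is its tensor with $\TT$; compare \cite[Section IV.2]{NS}. The inclusion $C_p\subset\TT$ gives a $C_p$-equivariant ring map $\bA^{\otimes p}\to\thh(\bA)$. Hence
\[
U(M)=\thh(\bA)\otimes_{\bA^{\otimes p}}M^{\otimes p}
\]
is a functor from $\bA$-modules to filtered spectra with $C_p$-action. The assignment $j\mapsto\Sph(j)$ is a symmetric monoidal functor on the ordered monoid $\ZZ$. So $U$ carries the canonical map $\bA(-\nu)\to\bA$ to the canonical map $\thh(\bA)(-c)\to\thh(\bA)$. By (\ref{eqn: factor}), the latter factors equivariantly through $U(\bA'(-\nu))$.

It remains to find the connectivity, for which we may forget the action. The filtered spectrum $U(\bA'(-\nu))$ is a finite extension of shifts $U(\bk)(j)$ with $j\leq-p$. Moreover $U(\bk)$ is obtained from $\thh(\bA)$ by applying $-\otimes_\bA\bk$ a total of $p$ times. It is steep by (\ref{eqn: steep}) and Lemma~\ref{lem: cells}. Therefore $U(\bA'(-\nu))^w$ is $(w+p)$-connective.\qed

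\subsection{The size of the graded pieces}

\begin{lem}\label{lem: size}
For all $n,W\geq0$,
\[
\sum_{w\leq W}\sum_{q\leq n}\ell\big(\pi_q\gr^w\thh(\bA)\big)\leq\ell(k)\,(n+1)\,(W+1)^e\,g_{\min(n,W)}.
\]
\end{lem}
\pf Let $G=\gr\bA$. This is an augmented commutative differential graded $k$-algebra, with a basis of monomials in the $x_i$ and the variables $Y$. By Lemma~\ref{lem: cells}, the weight $q$ part of $k\otimes_Gk$ is $\Sigma^qk^{\beta_q}$. Formula (\ref{eqn: coefficients}) gives $\thh(G)\otimes_Gk\simeq\thh(k)\otimes_k(k\otimes_Gk)$.

Filter the second factor of $\thh(G)\simeq\thh(G)\otimes_GG$ by weight. We see that $\thh(G)$ is built from suspensions of $\thh(k)$, one for each pair consisting of a monomial of $G$ and a basis element of $\Tor^A_*(k,k)$. The suspension is by the total degree of the pair, which is at most its total weight. Hence only pairs of weight at most $W$ and degree at most $\min(n,W)$ contribute to the sum. There are at most $(W+1)^eg_{\min(n,W)}$ of these, and each contributes at most $\ell(k)(n+1)$.\qed

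\section{\texorpdfstring{$\TC$}{TC} estimates}\label{sec: TC}

For a bounded below cyclotomic spectrum $M$ whose homotopy groups are finite $p$-groups, Nikolaus and Scholze \cite{NS} give fiber sequences
\[
\TC(M)\to M^{h\TT}\xrightarrow{\varphi_p-\mathrm{can}}M^{t\TT},\qquad\qquad \Sigma M_{h\TT}\to M^{h\TT}\xrightarrow{\mathrm{can}}M^{t\TT}.
\]
By Lemmas~\ref{lem: THH upper} and~\ref{lem: size}, this applies to each of the connective spectra $\thh(\bA)^w$. For $w\geq1$, define
\[
E^w=\TC\big(\thh(\bA)^w\big),\qquad\qquad E'^w=\Sigma\big(\thh(\bA)^w\big)_{h\TT}.
\]
Then $E^1\simeq\TC(A,\m)$ and $E'^1\simeq\Sigma\thh(A,\m)_{h\TT}$. There is no evident map between these two towers, but they agree on long intervals.

\begin{lem}\label{lem: bands}
Let $(D,D')$ be either $(E,E')$ or $(H\FF_p\otimes E,H\FF_p\otimes E')$.
\begin{enumerate}
\item If $1\leq a\leq b\leq pa$, then the diagrams $w\mapsto D^w/D^b$ and $w\mapsto D'^w/D'^b$, indexed by $a\leq w\leq b$, are equivalent. In particular, $\gr^wD\simeq\gr^wD'$ for all $w\geq1$.
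\item For each $q$ and $w$, the map $\pi_qD^v\to\pi_qD^w$ is zero for $v$ large enough.
\end{enumerate}
\end{lem}
\pf For $a\leq w\leq b$ we have $pw\geq b$. The Frobenius of $\thh(\bA)^w/\thh(\bA)^b$ therefore factors, naturally in $w$, through the Tate construction on $\thh(\bA)^b/\thh(\bA)^b\simeq0$. Comparing the two fiber sequences above proves (1).

The spectra $E^1$ and $\gr^wE$ are connective with finite homotopy groups. So the $E^w$ have finite homotopy groups and are uniformly bounded below. Proposition~\ref{prop: nilpotence} implies that $\lim_w\thh(\bA)^w\simeq0$. Homotopy fixed points commute with limits. Because $B\TT$ and $H\FF_p$ have finite skeleta, the functors $(-)_{h\TT}$ and $H\FF_p\otimes-$ commute with limits of uniformly bounded below towers. Thus $\lim_wD^w\simeq0$, and so $\lim_w\pi_qD^w=0$. For a tower of finite groups, this is equivalent to (2).\qed

\begin{lem}\label{lem: transfer}
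Let $(D,D')$ be as in Lemma~\ref{lem: bands}, and let $n,s\geq1$. Suppose that $\pi_qD'^{w+s}\to\pi_qD'^w$ is zero whenever $q\leq n\leq w$. Then $\pi_qD^{w+s}\to\pi_qD^w$ is zero whenever $q\leq n\leq w$ and $w\geq2s+1$.
\end{lem}
\pf Fix such $q$ and $w$, and consider the map
\begin{equation}\label{eqn: band map}
\pi_q\big(D'^{w+s}/D'^{w+2s+1}\big)\to\pi_q\big(D'^w/D'^{w+s+1}\big).
\end{equation}
The boundary of a class in the source lies in $\pi_{q-1}D'^{w+2s+1}$, and it dies in $\pi_{q-1}D'^{w+s+1}$. So the image of the class in $\pi_q\gr^{w+s}D'$ lifts to $\pi_qD'^{w+s}$. This lift dies in $\pi_qD'^w$. Hence (\ref{eqn: band map}) is zero.

Since $w+2s+1\leq pw$, Lemma~\ref{lem: bands}(1) shows that the corresponding map for $D$ is zero too. It follows that $\pi_qD^{w+s}$ and $\pi_qD^{w+s+1}$ have the same image in $\pi_qD^w$. Apply this with $w+1,w+2,\ldots$ in place of $w$. We find that the image of $\pi_qD^v$ in $\pi_qD^w$ is independent of $v\geq w+s$, and by Lemma~\ref{lem: bands}(2) it is zero.\qed

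\subsection{Case One: the upper bound}
\mbox{}\smallskip

\noindent\textbf{Proof of Theorem~\ref{thm: TC}(1). \ }
Let $q\leq n\leq w$. By Proposition~\ref{prop: nilpotence}, the map $\thh(\bA)^{w+c}\to\thh(\bA)^w$ is zero on homotopy groups in degrees at most $n$. So the induced map $\pi_qE'^{w+c}\to\pi_qE'^w$ lowers the filtration of the homotopy orbit spectral sequence. This filtration has at most $n+1$ steps. Hence the hypothesis of Lemma~\ref{lem: transfer} holds for $(E,E')$ with $s=(n+1)c$.

Put $W=3s+1$. Taking $w=2s+1$ in that lemma shows that $\pi_nE^W\to\pi_nE^1$ is zero. Using Lemma~\ref{lem: bands}(1), the homotopy orbit spectral sequence, and Lemma~\ref{lem: size}, we get
\[
\ell(\pi_nE^1)\leq\sum_{1\leq w<W}\ell\big(\pi_n\gr^wE'\big)\leq\ell(k)\,(n+1)\,(W+1)^e\,g_n=O(n^{e+1}g_n).
\]
Both assertions now follow from (\ref{eqn: g}).\qed

\subsection{Case Two: the lower bound}
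The preceding argument loses a factor of $n$ in the weight, which is too much for the lower bound. In mod $p$ homology we can avoid this loss by using the $C_p$-equivariance in Proposition~\ref{prop: nilpotence}.

Let $a_n$ be the dimension of the dual Steenrod algebra in degrees at most $n$. It has $O(\log n)$ algebra generators in this range, so $a_n=\exp(O(\log^2n))$. The mod $p$ homology of $H\ZZ/p^j$ has the same dimensions for every $j\geq1$. If $M$ is connective and its homotopy groups are finite $p$-groups, its Postnikov tower therefore gives
\begin{equation}\label{eqn: Steenrod}
\sum_{q\leq n}\dim H_q(M)\leq a_n\sum_{q\leq n}\dim\pi_q(M)/p.
\end{equation}

\noindent\textbf{Proof of Theorem~\ref{thm: comparison}. \ }
Let $(D,D')=(H\FF_p\otimes E,H\FF_p\otimes E')$. For an $H\FF_p$-module $M$ with $\TT$-action there is a Gysin sequence
\[
M_{hC_p}\to M_{h\TT}\to\Sigma^2M_{h\TT}.
\]
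The second map is the cap product with the Euler class of the circle bundle $BC_p\to B\TT$, which is zero mod $p$. So $\pi_*M_{hC_p}\to\pi_*M_{h\TT}$ is surjective. By Proposition~\ref{prop: nilpotence}, the map
\[
\big(H\FF_p\otimes\thh(\bA)^{w+c}\big)_{hC_p}\to\big(H\FF_p\otimes\thh(\bA)^w\big)_{hC_p}
\]
is zero on homotopy groups in degrees at most $w$. By surjectivity, the same holds for $\TT$-orbits.

Now let $n\geq2c+1$. We have verified the hypothesis of Lemma~\ref{lem: transfer} with $s=c$, and so
\begin{equation}\label{eqn: vanishing}
\pi_qD^{w+c}\to\pi_qD^w\ \text{ and }\ \pi_qD'^{w+c}\to\pi_qD'^w\ \text{ are zero for }q\leq n\leq w.
\end{equation}
Put $m=\lceil(n+2c)/p\rceil$, and note that $m\leq n$. We claim that
\begin{equation}\label{eqn: image}
\pi_nD^m\cong\operatorname{im}\Big(\pi_n\big(D^m/D^{n+2c}\big)\to\pi_n\big(D^m/D^{n+c}\big)\Big).
\end{equation}
Indeed, $\pi_nD^m$ injects into $\pi_n(D^m/D^{n+c})$, because $\pi_nD^{n+c}\to\pi_nD^n$ is zero. It lands in the displayed image. It fills that image because $\pi_{n-1}D^{n+2c}\to\pi_{n-1}D^{n+c}$ is zero. By (\ref{eqn: vanishing}), the same formula holds for $D'$. Since $n+2c\leq pm$, Lemma~\ref{lem: bands}(1) identifies the two images, and
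\[
\pi_nD^m\cong\pi_nD'^m.
\]

It remains to restore the weights below $m$. The dimensions of $\pi_nD^1$ and $\pi_nD^m$ differ by at most
\[
\sum_{1\leq w<m}\big(\dim\pi_n\gr^wD'+\dim\pi_{n+1}\gr^wD'\big),
\]
and the same bound applies to $D'$. By (\ref{eqn: Steenrod}), the homotopy orbit spectral sequence, and Lemma~\ref{lem: size}, this sum is at most $g_m\exp(o(n))$. By (\ref{eqn: g}), that is at most $\kappa^{n/p}\exp(o(n))$. Finally, $\pi_nD^1\cong H_n(K(A,\m))$ and $\pi_nD'^1\cong H_{n-1}(\thh(A,\m)_{h\TT})$.\qed

\smallskip
\noindent\textbf{Proof of Theorem~\ref{thm: TC}(2). \ }
There is nothing to prove unless $\kappa>1$. Write $M=\thh(A,\m)$. By Theorem~\ref{thm: THH}, and since the groups $\thh_n(k)$ have bounded length, the growth rate of $\ell(\pi_nM)$ is $\kappa$. The spectrum $M$ is an $A$-module. It is therefore a sum of Eilenberg--MacLane spectra whose homotopy groups are killed by $p^\nu$, so that
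\[
\ell(\pi_nM)\leq\nu\dim H_n(M)\leq\nu\big(\dim H_n(M_{h\TT})+\dim H_{n-1}(M_{h\TT})\big).
\]
The second inequality comes from the Gysin sequence $M\to M_{h\TT}\to\Sigma^2M_{h\TT}$. Thus $\dim H_n(M_{h\TT})$ has growth rate at least $\kappa$.

Because $\kappa^{1/p}<\kappa$, Theorem~\ref{thm: comparison} shows that $\dim H_n(\TC(A,\m))$ also has growth rate at least $\kappa$. By (\ref{eqn: Steenrod}), so does $\dim\TC_n(A,\m)/p$.\qed

\smallskip
This finishes the proof of Theorem~\ref{thm: TC}, and with it that of Theorem~\ref{thm: main}.

\section{Examples}\label{sec: examples}

The curvature has been computed for many rings whose $K$-groups are out of reach. We give two such families, and then turn to the rational and topological forms of the argument.

\subsection{Double points and Gorenstein rings}
If $\m^2=0$, then $\beta_n=e^n$. If $A$ is Gorenstein with $\m^3=0$ and $e\geq3$, then $\sum\beta_nt^n=(1-et+t^2)^{-1}$ by \cite{LA}. Theorem~\ref{thm: main} gives the following.

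\begin{cor}
Let $A$ be a finite commutative local ring of embedding dimension $e\geq 1$.
\begin{enumerate}
\item If $\m^2=0$, then $\limsup_n(\log|K_n(A)|)^{1/n}=e$.
\item If $A$ is Gorenstein, $\m^3=0$, and $e\geq3$, then
\[
\limsup_n(\log|K_n(A)|)^{1/n}=\tfrac12\big(e+\sqrt{e^2-4}\big).
\]
\end{enumerate}
\end{cor}

For rings containing a field, part (1) can be read off from \cite{LM} or \cite{Rig}. The dominant contribution to $K_n$ there comes from the primitive cyclic words of length $n$. About $e^{n/p}$ words of length $n$ are $p$th powers, which matches the error term in Theorem~\ref{thm: comparison}. Part (1) also covers mixed characteristic rings. For example, $\log|K_n|$ has growth rate $2$ for $\ZZ[x]/(p^2,px,x^2)$, while it is $O(n^5)$ for the complete intersection $\ZZ[x]/(p^2,x^2)$.

\subsection{The case of a finite dimensional \texorpdfstring{$\QQ$}{Q}-algebra}
In characteristic zero, Goodwillie's theorem takes the place of Sections~\ref{sec: filtered} and~\ref{sec: TC}.

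\begin{cor}
Let $A$ be a finite dimensional commutative local $\QQ$-algebra. If $A$ is a complete intersection, then $\dim K_n(A,\m)\otimes\QQ$ is bounded by a polynomial in $n$. Otherwise
\[
\limsup_{n\to\infty}\big(\dim K_n(A,\m)\otimes\QQ\big)^{1/n}=\kappa(A)>1.
\]
\end{cor}
\pf We may assume that $A$ is not a field. Let $M=\thh(A,\m)=\HH((A,\m)/\QQ)$. By \cite{Goo}, we have $K_n(A,\m)\otimes\QQ\cong\pi_{n-1}M_{h\TT}$. Connes' exact sequence gives $P_M\preceq(1+t)P_{M_{h\TT}}$ and $P_{M_{h\TT}}\preceq P_M/(1-t^2)$. Now apply Lemma~\ref{lem: THH upper} and Theorem~\ref{thm: THH}.\qed

\subsection{Relationship to the work of Vigu\'e-Poirrier}\label{sec: loops}
Vigu\'e-Poirrier \cite{Vig} proved her conjecture for wedges of spheres and for certain manifolds of small category. Lambrechts proved it for coformal spaces \cite{Lam} and for connected sums \cite{Lam2}. F\'elix, Halperin and Thomas \cite{FHT13} obtained further cases by comparing the free loop spaces in a fibration. The idea of using such a comparison is theirs. What we add is to apply it to all connected covers of $X$ at once, which leads to the inequality (\ref{eqn: doubling}).

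For the second assertion of Theorem~\ref{thm: loops} we need their asymptotic formula.

\begin{thm}[\cite{FHT09}]\label{thm: FHT}
Let $X$ be a rationally hyperbolic, simply connected finite complex of dimension $d$. Then $1<\kappa(X)<\infty$, and
\[
\sum_{i=j+2}^{j+d}\dim\pi_i(X)\otimes\QQ=\kappa(X)^{j+o(j)}.
\]
\end{thm}

\noindent\textbf{Proof of Theorem~\ref{thm: loops}. \ }
Let $(\Lambda V,d)$ be the minimal Sullivan model of $X$. Put $v_i=\dim V^i=\dim\pi_i(X)\otimes\QQ$ and $\kappa=\kappa(X)$. By \cite{VS}, a model of $LX$ is
\[
\cL=\Lambda(V\oplus\bar V),\qquad|\bar v|=|v|-1,\qquad\partial v=dv,\qquad\partial\bar v=-s(dv),
\]
where $s$ is the derivation with $sv=\bar v$ and $s\bar v=0$. The dimensions of $\cL$ have growth rate $\kappa$, so the growth rate of $b_n(LX)$ is at most $\kappa$.

Let $\cL_N$ be the quotient of $\cL$ by all $v$ and $\bar v$ with $|v|<N$, and let $P_N(t)$ be the Poincar\'e series of its cohomology. We remove the generators one at a time, in order of increasing $|v|$. By minimality, each generator $u$ is a cocycle at the stage when it is removed. Write $B$ for the algebra at that stage. There is a short exact sequence
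\[
0\to uB\to B\to B/(u)\to0,
\]
in which $uB$ is a shift of $B$ if $|u|$ is even, and a shift of $B/(u)$ if $|u|$ is odd. If $|u|\geq2$, the long exact sequence shows in both cases that removing $u$ multiplies the Poincar\'e series by at most $(1-t^{|u|-1})^{-1}$, coefficientwise.

If $|u|=1$, then $u$ is a barred generator, and the connecting map is an endomorphism $\theta$ of $H^q(B/(u))$ whose kernel is the image of $H^q(B)$. The differential preserves the number of barred letters, so $\theta$ lowers this number by one. Hence $\theta^{q+1}=0$, and $\dim H^q(B/(u))\leq(q+1)\dim H^q(B)$. There are finitely many such generators. It therefore suffices to prove the two lower bounds for the cohomology of $\cL_3$.

Let $N\geq3$. In $\cL_N$, the generators $v$ and $\bar v$ with $N\leq|v|\leq2N-2$ are cocycles, because $dv$ is decomposable. Products of distinct such $\bar v$ are independent in cohomology, as one sees by setting all unbarred generators equal to zero. Together with the preceding paragraphs, this gives
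\begin{equation}\label{eqn: loops}
\prod_{N\leq i\leq2N-2}(1+t^{i-1})^{v_i}\ \preceq\ P_N\ \preceq\ P_3\cdot\prod_{3\leq i<N}\big((1-t^{i-1})(1-t^{i-2})\big)^{-v_i}.
\end{equation}

Suppose that $0<t<1$ and $P_3(t)<\infty$, and put $S(N)=\sum_{i<N}v_it^i$. Taking logarithms in (\ref{eqn: loops}) gives a constant $C$ with $1+S(2N-1)\leq C(1+S(N))$ for all $N\geq3$. As in Theorem~\ref{thm: THH}, it follows that $S$ is polynomially bounded, and so $\kappa\leq1/t$. This proves the first assertion.

For the second, fix $0<\delta<1$. By Theorem~\ref{thm: FHT}, for every large $n$ there is an integer
\[
i=\frac{2\log n}{(1+\delta)\log\kappa}+O(1)\qquad\text{with}\qquad v_i=n^{2/(1+\delta)+o(1)}.
\]
Put $N=\lceil i/2\rceil+1$ and $m=\lfloor n/i\rfloor$. Then $N\leq i\leq2N-2$, and
\[
r:=\sum_{j<N}v_j\leq n^{1/(1+\delta)+o(1)}.
\]
Sum the coefficients of (\ref{eqn: loops}) through degree $n$. This yields
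\[
\binom{v_i}{m}\leq(n+1)^{2r}\sum_{q\leq n}\dim H^q(\cL_3).
\]
Here $(n+1)^{2r}=\exp(o(n))$, while
\[
\log\binom{v_i}{m}\geq m\log\frac{v_i}{m}=\Big(\frac{1-\delta}{2}+o(1)\Big)\,n\log\kappa.
\]
Letting $\delta$ tend to zero proves the second assertion.\qed

\smallskip
This has the geometric consequence which motivated the conjecture. Recall that a Riemannian metric is bumpy if all of its closed geodesics are nondegenerate, and that this condition is generic.

\begin{cor}
Let $X$ be a simply connected closed manifold which is rationally hyperbolic, and give it a bumpy metric. Then there is an $\epsilon>0$ such that, for all large $L$, there are at least $\exp(\epsilon L)$ geometrically distinct closed geodesics of length at most $L$.
\end{cor}
\pf By the theorem of Gromov \cite{Gro} and Ballmann--Ziller \cite{BZ}, there are constants $a,b>0$ such that, for large $L$, the number of these geodesics is at least $a\max_{i\leq bL}b_i(LX)$. Now apply the second assertion of Theorem~\ref{thm: loops}.\qed

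\end{document}
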